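\documentclass{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\eul}{\mathrm{eul}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\ff}{\mathfrak{f}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Vanishing dissipation for current-vortex sheets]{The vanishing dissipation limit for two-dimensional current-vortex sheets in flux coordinates}
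\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional incompressible MHD equations with small viscosity and resistivity of fixed ratio, for initial data that jump across finitely many magnetic field lines. We prove that the solutions converge, with a rate and on a time interval independent of the dissipation, to the current-vortex sheet solution of ideal MHD. The data are piecewise smooth. They need not be analytic, close to a planar sheet, or adapted to the dissipation. We assume that the field lines are graphs and that the jump of the velocity satisfies a stability condition, which reads $|u^+-u^-|<|B^+|+|B^-|$ when viscosity and resistivity are equal. The proof follows the approach used by Fradin in 2024 for stratified fluids in isopycnal coordinates, with the magnetic flux function in place of the density. The main point is that the equations in these coordinates can be symmetrized without differentiating the solution across the sheets.
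\end{abstract}
\maketitle

\section{Introduction}
\subsection{General setting}
We study the limit $\eps\to0$ in the equations of incompressible magnetohydrodynamics on $\T^2=(\R/\mathbb Z)^2$,
\begin{equation}\label{MHD}\tag{$M_\eps$}
\left\{\begin{aligned}
\partial_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla p&=\nu\eps\Delta u,\\
\partial_tB+u\cdot\nabla B-B\cdot\nabla u&=\eps\Delta B,\\
\dv u=\dv B&=0.
\end{aligned}\right.
\end{equation}
Here $u$ is the velocity, $B$ the magnetic field and $p$ the total pressure. The resistivity is $\eps\in(0,1]$, and the magnetic Prandtl number $\nu>0$ is fixed. We write $Z=(u,B)$.

For divergence-free data $Z_\ini\in L^2$, the system \eqref{MHD} has a unique global solution $Z^\eps$ in $C_tL^2\cap L^2_{t,\mathrm{loc}}H^1$, see \cite{ST}. It is smooth for $t>0$, and
\begin{equation}\label{smoothing}
\|Z^\eps(t)\|_{H^k}\le C_{\eps,k}\,t^{-k/2},\qquad 0<t\le1.
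\end{equation}
This classical bound follows by induction on $k$, after multiplying by $t^k$ the inequality $\frac{d}{dt}\|Z\|_{H^k}^2+c_\eps\|Z\|_{H^{k+1}}^2\le C_\eps(1+\|Z\|_{L^4}^4)\|Z\|_{H^k}^2$.

For $\eps=0$, the equations admit solutions with tangential discontinuities.

\begin{definition}\label{def:sheet}
A \emph{current-vortex sheet solution} on $[0,T]$ consists of Lipschitz functions $f_1<\dots<f_n<f_1+1$ of $(t,x)$, a Lipschitz pressure $p$, and fields $(u,B)$ with $\inf B_1>0$, such that the following holds. In each space-time region between two consecutive graphs $y=f_i(t,x)$, the fields are Lipschitz and solve $(M_0)$. Their traces $u^\pm,B^\pm$ from above and below each graph satisfy
\[
\partial_tf_i=u^\pm\cdot N,\qquad B^\pm\cdot N=0,\qquad N=(-\partial_xf_i,1).
\]
\end{definition}

Such a solution is a weak solution of $(M_0)$. Without magnetic field, vortex sheets suffer from the Kelvin--Helmholtz instability, and their Cauchy theory is set in analytic spaces \cite{SSBF}. A tangential field can suppress this instability \cite{Syr}. In two dimensions, a planar sheet is linearly stable when
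\begin{equation}\label{syr}
|u^+-u^-|^2<2\big(|B^+|^2+|B^-|^2\big).
\end{equation}
The nonlinear free boundary problem is now understood in Sobolev spaces. We refer to \cite{Tr05,CW,Tr09} for compressible fluids and to \cite{CMST,SWZ} for incompressible ones.

These works leave open whether the free boundary problem describes a weakly dissipative plasma, that is, whether the solutions of \eqref{MHD} converge to the current-vortex sheet. For multidimensional shocks, the corresponding question was answered in \cite{GMWZ}. A current-vortex sheet is a characteristic discontinuity, and dissipation spreads it into a layer of Prandtl type, of width $\sqrt{\eps t}$, whose position is unknown. The usual energy estimate for the difference of two solutions then loses a factor $\exp(C\sqrt{t/\eps})$. When $B=0$, subsequences converge to some weak solution if the vorticity has a sign \cite{De,Ma}, and thin layers have been studied for analytic data \cite{CS,CLS}.

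The closest results that we know are due to Liu, Xie and Yang \cite{LXY1,LXY2}. They solve the MHD boundary layer equations in Sobolev spaces when the tangential field does not vanish, and they justify the Prandtl expansion along a fixed flat wall. We are not aware of any result on the convergence of the solutions of \eqref{MHD} to a curved current-vortex sheet. We prove one here.

\subsection{Flux coordinates}
Fradin \cite{Fr} solves the stratified Euler equations by using the level sets of the density as coordinate surfaces. Since the density is transported, there is no advection across these surfaces. He then recovers the symmetric structure of the equations through Alinhac's good unknown \cite{Al}, and treats normal derivatives by incompressibility. See \cite{BD,BCSW} for other uses of these isopycnal coordinates. We apply this idea to the magnetic flux function. For the boundary layer equations, a related change of variables appears in \cite{LXY1}.

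The means of $u$ and $B$ are conserved. For our data, $B_1$ is positive and $B$ is tangent to a graph, so that $B_2$ has mean zero. After a Galilean transformation and a change of the unit of time, we may and do assume
\[
\int_{\T^2}u=0,\qquad\int_{\T^2}B=\mathbf e_1 .
\]
Then $B=\nabla^\perp\psi:=(\partial_y\psi,-\partial_x\psi)$, with $\psi-y$ periodic and of mean zero, and
\begin{equation}\label{psi}
\partial_t\psi+u\cdot\nabla\psi=\eps\Delta\psi .
\end{equation}
As long as $B_1>0$, we define $\eta$ and $\varphi$ by
\[
\psi(t,x,\eta(t,x,r))=r,\qquad\varphi(t,x,r)=(t,x,\eta(t,x,r)).
\]
The function $\eta-r$ is periodic. It has mean zero, because $\int(\eta-r)\,dr=\int(y-\psi)\partial_y\psi\,dy=\int(y-\psi)\,dy$.

From now on, $Z$ and $p$ denote the unknowns composed with $\varphi$, and $\nabla=(\partial_x,\partial_r)$. The original unknowns carry the superscript ``eul'', and the Eulerian operators carry the superscript $\varphi$. We write
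\[
u=(V,w),\qquad B=(b,bs),\qquad h=1/b,\qquad q=w-sV,
\]
so that $\nabla\eta=(s,h)$. We also set
\[
\cK=\begin{pmatrix}h&0\\-s&1\end{pmatrix},\qquad A=b\,\cK\cK^T,\qquad F=\cK u=(hV,q),\qquad H=\cK\mathbf e_1=(h,-s).
\]
All these quantities are smooth functions of $Z$ on $\{b>0\}$. By the chain rule and \eqref{psi},
\begin{equation}\label{chain}
\begin{gathered}
\nabla^\varphi=b\,\cK^T\nabla,\qquad \dv^\varphi g=b\dv(\cK g),\qquad B\cdot\nabla^\varphi=b\,\partial_x,\\
\partial_t^\varphi+u\cdot\nabla^\varphi=\partial_t+V\partial_x+\eps J\partial_r,\qquad\partial_t\eta=q-\eps hJ,
\end{gathered}
\end{equation}
where $J=(\Delta\psi)\circ\varphi=b\dv(A\mathbf e_2)$.

In Eulerian coordinates, $\Delta p=2\det\nabla u-2\det\nabla B$. With $\{f,g\}=\partial_xf\,\partial_rg-\partial_rf\,\partial_xg$, this becomes
\[
\dv(A\nabla p)=2\{V,w\}-2\{b,bs\}=2\{V,q\}+\{V^2-b^2,s\}.
\]
Now $\{f,g\}=\dv\big(f(\partial_rg,-\partial_xg)\big)$. The fields $F$ and $H$ are divergence-free by \eqref{chain}, so that $(\partial_rq,-\partial_xq)=-\partial_xF$ and $(\partial_rs,-\partial_xs)=\partial_xH$. Hence \eqref{MHD} takes the form
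\begin{equation}\label{E}\tag{$E$}
\left\{\begin{aligned}
&\partial_tZ+\cA\,\partial_xZ+(b\,\cK^T\nabla p,0)=\ff,\\
&\dv F=\dv H=0,\\
&\dv(A\nabla p+G)=0,
\end{aligned}\right.
\end{equation}
where
\[
\cA=\begin{pmatrix}VI_2&-bI_2\\-bI_2&VI_2\end{pmatrix},\qquad G=2V\partial_xF-(V^2-b^2)\partial_xH,
\]
and where $\ff=\eps\cV[Z]$ with
\begin{equation}\label{visc}
\cV[Z]:=\bD\,b\dv(A\nabla Z)-J\partial_rZ=\bD\dv(a\nabla Z)+\mathcal Q(Z)(\nabla Z,\nabla Z).
\end{equation}
Here $\bD=\mathrm{diag}(\nu I_2,I_2)$, $a=bA$, and $\mathcal Q(Z)$ is a bilinear map depending smoothly on $Z$. The essential feature of the evolution equation is that $\partial_rZ$ appears only in terms with a factor $\eps$.

\subsection{Ansatz}
Let $\ell=\sqrt{\eps t}$. For small times, diffusion dominates near a sheet. At signed distance $\sigma\ell$ from it, we expect the solution to be close to
\begin{equation}\label{profile}
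u^\flat(\sigma)=u_\ini^-+(u_\ini^+-u_\ini^-)E(\sigma/\sqrt\nu),\qquad B^\flat(\sigma)=B_\ini^-+(B_\ini^+-B_\ini^-)E(\sigma),
\end{equation}
where $E(\sigma)=(4\pi)^{-1/2}\int_{-\infty}^\sigma e^{-z^2/4}dz$. We look for the solution in flux coordinates as $Z=Z^a+U$. The reference solution $Z^a$ begins with the profile \eqref{profile}, and it solves the equations up to an error $O(t^M)$ that is uniform in $\eps$. This error is not small with $\eps$, and no boundary layer equation has to be solved.

\subsection{Main result}
Let $f_{1,\ini}<\dots<f_{n,\ini}<f_{1,\ini}+1$ be smooth functions on $\T$, and let $\Gamma\subset\T^2$ be the union of their graphs. We assume that
\begin{equation}\label{H1}\tag{H.1}
\begin{gathered}
Z_\ini\text{ is $C^\infty$ up to the boundary in each region between consecutive graphs},\\
\dv u_\ini=\dv B_\ini=0\text{ in }\mathcal D'(\T^2),\qquad B_\ini^\pm\cdot N=0\text{ on }\Gamma .
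\end{gathered}
\end{equation}
The counterpart of a stable stratification is the assumption
\begin{equation}\label{H2}\tag{H.2}
\inf B_{\ini,1}>0 .
\end{equation}
Finally, let $\beta=2\sqrt\nu/(1+\nu)\in(0,1]$. We assume that at each point of $\Gamma$,
\begin{equation}\label{H3}\tag{H.3}
|u^\flat(\sigma)-u^\flat(\sigma')|<\beta\big(|B^\flat(\sigma)|+|B^\flat(\sigma')|\big)\qquad\text{for all }\sigma,\sigma'\in[-\infty,\infty].
\end{equation}

\begin{theorem}\label{thm}
Let $\nu>0$ and assume \eqref{H1}, \eqref{H2}, \eqref{H3}. There exist $T,C>0$ such that the following holds. There is a unique current-vortex sheet solution $Z^{0,\eul}$ on $[0,T]$ with data $Z_\ini$. For all $\eps\in(0,1]$ and $t\in(0,T]$, the solution of \eqref{MHD} with the same data satisfies $b^\eps\ge1/C$ and
\begin{gather}
\|(Z^\eps,\partial_xZ^\eps,\nabla p^\eps)(t)\|_{L^\infty}+(\eps t)^{1/2}\|\nabla Z^\eps(t)\|_{L^\infty}+(\eps t)^{1/4}\|\nabla Z^\eps(t)\|_{L^2}\le C,\label{thm1}\\
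\|(Z^\eps-Z^0)(t)\|_{L^2}+\|(\eta^\eps-\eta^0)(t)\|_{H^1}\le C(\eps t)^{1/4},\label{thm2}
\end{gather}
where each solution is written in its own flux coordinates. In Eulerian coordinates,
\begin{equation}\label{thm3}
\|(Z^{\eps,\eul}-Z^{0,\eul})(t)\|_{L^\kappa}\le C(\eps t)^{1/(4\kappa)},\qquad1\le\kappa<\infty .
\end{equation}
\end{theorem}

\begin{remark}\label{rk:cond}
If $\nu=1$, the difference of the two sides of \eqref{H3} is a convex function of $(E(\sigma),E(\sigma'))\in[0,1]^2$. Hence \eqref{H3} is equivalent to
\begin{equation}\label{cond1}
|u_\ini^+-u_\ini^-|<|B_\ini^+|+|B_\ini^-|.
\end{equation}
When $|B_\ini^+|=|B_\ini^-|$, this is the whole stable range \eqref{syr}. For any $\nu$, \eqref{H3} holds as soon as $|u_\ini^+-u_\ini^-|<2\beta\min|B_\ini^\pm|$. In particular, if the initial velocity is continuous, the theorem applies to every $\nu$ and to jumps of $B$ of any size compatible with \eqref{H2}.
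\end{remark}

\begin{remark}
By \eqref{thm1}, the energy dissipated up to time $t$ is $O(\sqrt{\eps t})$. This bound and the rate \eqref{thm2} are optimal. Both are attained when $B=\mathbf e_1$ and $u=(V(t,y),0)$, where $V$ solves the heat equation with piecewise constant data. We do not claim that \eqref{thm3} is optimal.
\end{remark}

\begin{remark}
In contrast with \cite{LXY2}, the layer lies along a free curve, and it starts from zero width with an amplitude of order one. The existence of the ideal solution is not assumed, since it is obtained as the limit.
\end{remark}

\subsection{Perspectives}
We do not prove that \eqref{H2} or \eqref{H3} is necessary, but some restriction beyond \eqref{syr} is expected. Thin resistive layers in which the field reverses are subject to the plasmoid instability \cite{LSC}. Smooth layers can also be unstable below the Kelvin--Helmholtz threshold, through an Alfv\'en resonance \cite{HYCG}. It would be interesting to decide whether \eqref{cond1} is the exact threshold for $\nu=1$. A similar gap between a sharp interface and a thin layer is observed numerically for stratified fluids in \cite{Fr2}. Another natural extension would be to require \eqref{H2} only near the sheets.

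\subsection{Structure of the proof and plan of the paper}
In Section \ref{sec:p} we estimate the pressure. In Section \ref{sec:en} we symmetrize \eqref{E}, and we prove an $L^2$ stability estimate and a high-order estimate for $U$. The latter is uniform in $\eps$, but has a coefficient $K/t$. In Section \ref{sec:c} we overcome this singularity by taking $M$ large compared with $K$, as is usual for Fuchsian problems, and we prove Theorem \ref{thm}. Appendix \ref{A} recalls some calculus inequalities. The reference solution is constructed in Appendix \ref{B}.

\subsection{Notations}
\begin{itemize}
\item We always have $\eps,t\in(0,1]$. We set $D=(\partial_x,\ell\partial_r)$, and we often use $\eps/\ell^2=1/t$.
\item The norm of $L^\infty(\T^2)$ is $\|\cdot\|_\infty$. The tangential norms are $\|g\|_k^2=\sum_{j\le k}\|\partial_x^jg\|_{L^2(\T^2)}^2$.
\item For $r_0\in\R$, the local norms of a periodic function $g$ are
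\[
|g|_{k,r_0}^2=\sum_{|\alpha|\le k}\int_{\T\times\R}|D^\alpha g|^2\,\omega_{r_0}\,dx\,dr,\qquad\omega_{r_0}=\frac{\ell}{\ell^2+(r-r_0)^2}.
\]
\item The value of a quantity $g$ on the reference solution is $g^a$, and $\delta g=g-g^a$.
\end{itemize}

\section{Pressure estimates}\label{sec:p}
\subsection{Statement of the results}
We fix constants $m,K_0>0$ and a smooth function $c(x,r)$ on $\T^2$. In this section and in Subsection \ref{sub:high}, $(Z,p)$ is a smooth solution of \eqref{E} with $\ff=\eps\cV[Z]$, and $(Z^a,p^a)$ is a smooth solution with $\ff=\eps\cV[Z^a]+R$. We assume
\begin{gather}
\beta b^a-|V^a-c|\ge2m,\qquad\|D^\alpha Z^a\|_\infty+\ell^{1/2}\|\partial_rD^\alpha Z^a\|_0\le K_0\quad(|\alpha|\le10),\label{H4}\tag{H.4}\\
\|D^\alpha R\|_\infty+\ell^{1/2}\|\partial_rR\|_0\le t^M\quad(|\alpha|\le6).\label{H5}\tag{H.5}
\end{gather}
We measure $U=Z-Z^a$ by
\[
\cU^2=\|U\|_6^2+\sup_{r_0}|U|_{3,r_0}^2+\ell\|\partial_rU\|_0^2 .
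\]
By \eqref{emb}, $\|U\|_\infty+\|DU\|_\infty\lesssim\cU$. We choose $m_1\in(0,1]$ so that $\cU\le m_1$ implies $\|U\|_\infty\le m/2$, and we assume
\begin{equation}\label{H6}\tag{H.6}
\cU\le m_1 .
\end{equation}
The implicit constants depend only on $\nu,m,K_0,c$. In particular, they are independent of $\eps$, $t$, $r_0$ and $M$. The assumptions give
\begin{equation}\label{Zb}
\beta b-|V-c|\ge m,\qquad\|Z\|_\infty+\|DZ\|_\infty+\|Z\|_6+|Z|_{3,r_0}+\ell^{1/2}\|\partial_rZ\|_0\lesssim1 .
\end{equation}
In particular $b\ge m$, and $A$ and $a$ are uniformly positive definite. Let
\[
\pi=\delta p,\qquad\Pi=\delta(b\,\cK^T\nabla p).
\]

\begin{proposition}\label{p1}
Under \eqref{H4} and \eqref{H6}, we have $\|\nabla p\|_\infty+\|\partial_x\nabla p\|_\infty\lesssim1$ and
\[
\|\nabla\pi\|_5+\|\Pi\|_5+\|\partial_x^6\Pi-b\,\cK^T\nabla\partial_x^6\pi\|_0\lesssim\cU .
\]
\end{proposition}

The second result allows us to treat the pressure as a source term in the other two parts of $\cU$.

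\begin{proposition}\label{p2}
There is $T_0>0$, depending only on $\nu,m,K_0,c$, such that under the same assumptions and for $t\le T_0$,
\[
|\Pi|_{3,r_0}\lesssim\cU+\ell\,|\nabla U|_{3,r_0},\qquad\ell^{1/2}\|\partial_r\Pi\|_0\lesssim\cU .
\]
\end{proposition}

\subsection{Proofs of the results}
\subsubsection{An elliptic equation with layered coefficients}
In the next lemma, $A$, $S$ and $\pi$ are arbitrary.

\begin{lemma}\label{ell}
Let $A,S,\pi$ be smooth on $\T^2$, with $A$ symmetric and uniformly positive definite. Assume that $X=A\nabla\pi+S$ is divergence-free.
\begin{enumerate}
\item The norms $\|\partial_x^j\nabla\pi\|_\infty$, $j\le k$, are bounded in terms of the ellipticity constant and of $\|\partial_x^j(A,S)\|_\infty$, $j\le k+2$.
\item We have $\|(\nabla\pi,X)\|_5+\|\nabla\pi\|_\infty\le C(\|S\|_5+\|S\|_\infty)$, where $C$ depends only on the ellipticity constant, $\|A\|_\infty$, $\|\partial_xA\|_\infty$ and $\|A\|_5$.
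\end{enumerate}
\end{lemma}

\begin{proof}
Apply $\partial_x^j$ to $\dv X=0$ and test with $\partial_x^j\pi$. This gives
\begin{equation}\label{ell1}
\|\partial_x^j\nabla\pi\|_0\lesssim\|\partial_x^jS\|_0+\|[\partial_x^j,A]\nabla\pi\|_0 .
\end{equation}
Next, $\partial_r(\partial_x\pi,X_2)=\partial_x(\partial_r\pi,-X_1)$. Hence \eqref{emb} gives
\begin{equation}\label{ell2}
\|\partial_x^j(\partial_x\pi,X_2)\|_\infty\lesssim\|(\nabla\pi,X)\|_{j+2},\qquad\text{while}\qquad\partial_r\pi=\frac{X_2-S_2-A_{21}\partial_x\pi}{A_{22}} .
\end{equation}
The first point follows from \eqref{ell1}, used inductively for $j\le k+2$, and from \eqref{ell2}.

For the second point, \eqref{ell1}, \eqref{prod} and \eqref{comm} give
\[
\|(\nabla\pi,X)\|_0\lesssim\|S\|_0,\qquad\|(\nabla\pi,X)\|_5\lesssim\|S\|_5+\|\nabla\pi\|_\infty .
\]
By \eqref{ell2} and \eqref{interp}, for any $\iota>0$,
\[
\|\nabla\pi\|_\infty\le C\|S\|_\infty+\iota\|(\nabla\pi,X)\|_5+C_\iota\|S\|_0 .
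\]
We conclude by taking $\iota$ small.
\end{proof}

\subsubsection{Proof of Proposition \ref{p1}}
Let $X=A\nabla p+G$ and
\[
\varpi=(\partial_xp,\;X_2,\;\partial_xq,\;\partial_xs).
\]
Since $G_2=2V\partial_xq+(V^2-b^2)\partial_xs$, the formula in \eqref{ell2} expresses $\nabla p$ as a smooth function of $(Z,\varpi)$. The three divergence constraints in \eqref{E} give
\begin{equation}\label{varpi0}
\partial_r\varpi=\partial_x\big(\partial_rp,\,-X_1,\,-\partial_x(hV),\,\partial_xh\big).
\end{equation}
Therefore there are smooth functions $\Psi,\Xi$ such that
\begin{equation}\label{varpi}
b\,\cK^T\nabla p=\Psi(Z,\varpi),\qquad\partial_r\varpi=\partial_x\big(\Xi(Z,\partial_xZ,\varpi)\big).
\end{equation}
The same identities hold for the reference solution. By Lemma \ref{ell}(1) and \eqref{H4}, and then by induction on the number of normal derivatives in \eqref{varpi},
\begin{equation}\label{pa}
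\sum_{j\le6}\|\partial_x^j(\nabla p^a,\varpi^a)\|_\infty+\|\partial_r\varpi^a\|_\infty+\sum_{|\alpha|\le3}\|D^\alpha\varpi^a\|_\infty\lesssim1 .
\end{equation}

The field $\delta X=A\nabla\pi+S$ is divergence-free, with $S=\delta A\,\nabla p^a+\delta G$. By \eqref{comp}, applied with $\zeta=(U,\partial_xU)$, we have $\|S\|_5+\|S\|_\infty\lesssim\cU$. Lemma \ref{ell}(2) yields
\begin{equation}\label{pi}
\|(\nabla\pi,\delta X)\|_5+\|\nabla\pi\|_\infty\lesssim\cU .
\end{equation}
Since $\Pi=b\,\cK^T\nabla\pi+\delta(b\,\cK^T)\nabla p^a$, the two bounds on $\Pi$ follow from \eqref{pa}, \eqref{pi} and Lemma \ref{calc}.

By \eqref{pi} and \eqref{varpi0}, and then by \eqref{emb}, we also have
\begin{equation}\label{dvarpi}
\|\delta\varpi\|_5+\|\partial_r\delta\varpi\|_4+\sum_{j\le3}\|\partial_x^j\delta\varpi\|_\infty\lesssim\cU .
\end{equation}
Thus $\varpi$ and $\partial_x\varpi$ are bounded, and so are $\nabla p$ and $\partial_x\nabla p$. \qed

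\subsubsection{Proof of Proposition \ref{p2}}
The tangential derivatives of $\delta\varpi$ are bounded by \eqref{dvarpi}. For the others we use \eqref{varpi} and \eqref{comp}, with $\zeta=(U,\partial_xU,\delta\varpi)$:
\[
|\delta\varpi|_{3,r_0}\lesssim\cU+|\ell\partial_r\delta\varpi|_{2,r_0}\lesssim\cU+\ell\,|\delta\Xi|_{3,r_0}\lesssim\cU+\ell\,|\partial_xU|_{3,r_0}+\ell\,|\delta\varpi|_{3,r_0}.
\]
The last term is absorbed if $T_0$ is small, because $\ell\le\sqrt{T_0}$. Since $\Pi=\delta\Psi$, the first estimate follows from \eqref{comp}.

For the second one, the chain rule and \eqref{dvarpi} give the pointwise bound
\[
|\partial_r\Pi|\lesssim|\partial_rU|+|\partial_r\delta\varpi|+\cU\,\big(|\partial_rZ^a|+|\partial_r\varpi^a|\big).
\]
We conclude with \eqref{H4}, \eqref{pa} and \eqref{dvarpi}. \qed

\section{A priori energy estimates}\label{sec:en}
\subsection{The energy functional}
Let
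\[
\lambda=\frac{V-c}{b},\qquad\bM(\lambda)=\begin{pmatrix}I_2&-\lambda I_2\\-\lambda I_2&I_2\end{pmatrix}.
\]
Tangential derivatives $W$ of $U$ will be measured by $\int h\,\bM(\lambda)W\cdot W$. We use three elementary facts, valid for any real $\lambda$.
\begin{itemize}
\item The matrix $\bM(\lambda)\cA$ is symmetric.
\item The matrix $\bM(\lambda)$ is positive definite if $|\lambda|<1$.
\item The symmetric part of $\bM(\lambda)\bD$ is positive definite if $\lambda^2(1+\nu)^2<4\nu$, that is, if $|\lambda|<\beta$.
\end{itemize}
The particular value of $\lambda$ is chosen to handle the pressure.

\begin{lemma}\label{good}
Let $Z,Z'$ be two states with $b,b'>0$, and let primes denote quantities computed from $Z'$. Then
\begin{equation}\label{good1}
\cK\big((u-u')-\lambda'(B-B')\big)=(F-F')-c\,(H-H').
\end{equation}
Consequently, for any $\dot Z=(\dot u,\dot B)\in\R^4$,
\begin{equation}\label{good2}
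\cK(\dot u-\lambda\dot B)=dF(Z)\dot Z-c\,dH(Z)\dot Z .
\end{equation}
\end{lemma}

\begin{proof}
For $g\in\R^2$ we have $(\cK-\cK')g=g_1(H-H')$. Since $\cK u=F$ and $\cK B=\mathbf e_1$,
\[
F-F'=\cK(u-u')+V'(H-H'),\qquad0=\cK(B-B')+b'(H-H').
\]
As $V'-\lambda'b'=c$, this gives \eqref{good1}. We obtain \eqref{good2} by differentiating at $Z'=Z$.
\end{proof}

The right-hand side of \eqref{good1} combines two divergence-free fields, and its only coefficient is the smooth function $c$. The rapid variation of $\lambda$ across the layer has disappeared.

\begin{remark}
Alinhac's good unknown $\dot u-\dot\eta\,\partial_y^\varphi u$, used in \cite{Fr}, is not bounded uniformly here, since $\partial_y^\varphi u$ has size $1/\ell$. Adding to it the divergence-free field with stream function $(V-c)\dot\eta$ removes the singular term, and gives $\dot u-\lambda\dot B$ up to a term of lower order. The matrix $\bM$ is the secondary symmetrizer of Trakhinin \cite{Tr05}, adapted to incompressible flows in \cite{CMST}. In these works $\lambda$ is chosen to cancel a boundary term on the sheet.
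\end{remark}

\subsection{An estimate at low regularity}
The next result requires no regularity in $r$.

\begin{proposition}\label{stab}
Let $(Z,p)$ and $(Z',p')$ solve \eqref{E} on $(0,T)$, $T\le1$, with sources $\ff,\ff'\in L^1(0,T;L^2)$. Assume that $Z,\partial_xZ,h,\nabla p$ and the corresponding primed quantities are bounded, that $b,b'>0$, and that $b'-|V'-c|\ge m$. Then
\[
\|(Z-Z')(t)\|_0\le C\|(Z-Z')(0)\|_0+C\int_0^t\big(\|\ff\|_0+\|\ff'\|_0\big)\,d\tau,
\]
where $C$ depends only on these bounds, on $m$ and on $c$.
\end{proposition}

\begin{proof}
In this proof $U=Z-Z'$, and $\pi=p-p'$ is normalized to have mean zero. Writing $G=\mathcal G(Z)\partial_xZ$, we have
\begin{gather*}
\partial_tU+\cA\partial_xU+(b\,\cK^T\nabla\pi,0)=\ff-\ff'+O(|U|),\\
\dv(A\nabla\pi+S)=0,\qquad S=\mathcal G(Z)\partial_xU+O(|U|).
\end{gather*}
Let $\chi$ solve $\dv(A\nabla\chi)=\pi$. Then $\|\nabla\chi\|_0\lesssim\|\pi\|_0$. By difference quotients, $\dv(A\nabla\partial_x\chi)=\dv(\pi\mathbf e_1-\partial_xA\,\nabla\chi)$, so that $\|\nabla\chi\|_1\lesssim\|\pi\|_0$. An integration by parts in $x$ gives
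\[
\|\pi\|_0^2=\int S\cdot\nabla\chi\lesssim\|U\|_0\|\nabla\chi\|_1,\qquad\text{hence}\qquad\|\pi\|_0\lesssim\|U\|_0 .
\]

We now test the equation for $U$ with $\cW U$, where $\cW=h\,\bM(\lambda')$. This matrix is uniformly positive definite. Moreover $\cW\cA$ is symmetric, $\partial_x(\cW\cA)$ is bounded, and $|\partial_t\cW|\lesssim1+|\ff|+|\ff'|$. By \eqref{good1}, the pressure term equals
\[
\int\nabla\pi\cdot\big((F-F')-c(H-H')\big)=\int\pi\,\nabla c\cdot(H-H')=O(\|U\|_0^2).
\]
Since $U$ is bounded, we obtain
\[
\frac d{dt}\int\cW U\cdot U\lesssim\|U\|_0^2+\big(\|\ff\|_0+\|\ff'\|_0\big)\|U\|_0 .
\]
Gr\"onwall's lemma concludes the proof.
\end{proof}

\subsection{Estimates without loss of derivatives}\label{sub:high}
\begin{proposition}\label{high}
Assume that \eqref{H4}, \eqref{H5}, \eqref{H6} hold on $(0,T]$, with $T\le T_0$, and that $\cU(t)\to0$ as $t\to0$. There is $K\ge1$, depending only on $\nu,m,K_0,c$, such that for $t\le T$,
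\begin{equation}\label{main}
\cU(t)^2+\int_0^t\eps\ell\,\|\nabla\partial_rU\|_0^2\,d\tau\le K\int_0^t\Big(\frac{\cU(\tau)^2}{\tau}+\tau^{2M}\Big)d\tau .
\end{equation}
\end{proposition}

The three parts of $\cU$ are estimated with the same inequality, for three choices of a scalar weight $\omega$ and a matrix $\cW$:
\begin{enumerate}
\item[(a)] $\omega=1$ and $\cW=h\,\bM(\lambda)$, on $\T^2$;
\item[(b)] $\omega=\omega_{r_0}$ and $\cW=\omega I_4$, on $\T\times\R$;
\item[(c)] $\omega=1/\ell$ and $\cW=\omega I_4$, on $\T^2$.
\end{enumerate}
In each case $\cW$ is comparable to $\omega I_4$, by \eqref{Zb}.

\begin{lemma}\label{basic}
There is $c_0>0$ with the following property. If smooth periodic functions satisfy
\begin{equation}\label{lin}
\partial_tW+\cA\partial_xW-\eps\bD\dv(a\nabla W)+(P,0)=f+\eps\dv g,
\end{equation}
then in each of the three cases
\[
\frac d{dt}\int\cW W\cdot W+c_0\eps\int\omega|\nabla W|^2\le C\int\omega\Big(\frac{|W|^2}t+|f||W|+\eps|g|^2\Big)-2\int\cW W\cdot(P,0).
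\]
\end{lemma}

\begin{proof}
Since $\cW$ and $\cW\cA$ are symmetric,
\begin{multline*}
\frac d{dt}\int\cW W\cdot W=\int\big(\partial_t\cW+\partial_x(\cW\cA)\big)W\cdot W+2\int\cW W\cdot\big(f-(P,0)\big)\\
-2\eps\sum_i\int\partial_i(\cW W)\cdot\Big(\sum_ja_{ij}\bD\,\partial_jW+g_i\Big).
\end{multline*}
By \eqref{Zb}, we have $|\partial_x(\cW\cA)|\lesssim\omega$ and $|\nabla\cW|\lesssim\omega/\ell$. Since $a$ is symmetric and $|\lambda|$ stays away from $\beta$, we also have $\sum_{i,j}a_{ij}\,\partial_iW\cdot\cW\bD\,\partial_jW\gtrsim\omega|\nabla W|^2$.

In cases (b) and (c), $|\partial_t\cW|\lesssim\omega/t$. In case (a), we use \eqref{E}, \eqref{visc} and Proposition \ref{p1} to write $\partial_tZ=O(1/t)+\eps\bD\dv(a\nabla Z)$. Hence $\partial_t\cW$ is the sum of a term $O(1/t)$ and of the divergence of a term $O(\eps/\ell)$, which we integrate by parts.

The resulting error terms involving $\nabla W$ or $g$ are bounded by
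\[
C\eps\int\omega\Big(\frac{|W||\nabla W|}\ell+\frac{|W||g|}\ell+|g||\nabla W|\Big).
\]
We conclude by Young's inequality and $\eps/\ell^2=1/t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
\textbf{Step 1: the differentiated equations.}
The difference $U$ satisfies
\[
\partial_tU+\cA\partial_xU-\eps\bD\dv(a\nabla U)+(\Pi,0)=Q-R,
\]
where
\[
Q=-\delta\cA\,\partial_xZ^a+\eps\bD\dv(\delta a\,\nabla Z^a)+\eps\,\delta\big(\mathcal Q(Z)(\nabla Z,\nabla Z)\big).
\]
Since $t\eps=\ell^2$, there is a smooth function $\Phi$, with $\Phi(\Lambda,0)=0$, such that
\begin{equation}\label{Q}
tQ=\Phi(\Lambda,\zeta),\qquad\Lambda=(t,Z^a,\partial_xZ^a,\ell\nabla Z^a,\ell^2\nabla^2Z^a),\qquad\zeta=(U,\ell\nabla U).
\end{equation}
Note that $\|\zeta\|_\infty\lesssim\cU$. The function $W=D^\alpha U$ solves \eqref{lin} with $P=D^\alpha\Pi$ and
\[
f_\alpha=D^\alpha(Q-R)-[D^\alpha,\cA]\partial_xU+\frac{\alpha_2}{2t}D^\alpha U,\qquad g_\alpha=\bD[D^\alpha,a]\nabla U .
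\]

In case (a), let $|\cdot|_j=\|\cdot\|_j$, $k=6$ and $\alpha_2=0$. In case (b), let $|\cdot|_j=|\cdot|_{j,r_0}$ and $k=3$. For $|\alpha|\le k$ and any $\iota>0$, Lemma \ref{calc} gives
\begin{align*}
|f_\alpha|_0&\lesssim\frac{\cU}t+\sqrt{\frac\eps t}\,|\nabla U|_k+t^M,\\
|g_\alpha|_0&\le C\big(|\nabla U|_{k-1}+\|\nabla U\|_\infty\big)\le\iota|\nabla U|_k+C_\iota\frac{\cU}\ell .
\end{align*}
We apply Lemma \ref{basic}, sum over $\alpha$ and take $\iota$ small. In both cases,
\begin{equation}\label{sum}
\frac d{dt}\sum_\alpha\int\cW D^\alpha U\cdot D^\alpha U+\frac{c_0}2\eps|\nabla U|_k^2\le C\Big(\frac{\cU^2}t+t^{2M}\Big)-2\sum_\alpha I_\alpha,
\end{equation}
where $I_\alpha=\int\cW D^\alpha U\cdot(D^\alpha\Pi,0)$.

\smallskip\noindent\textbf{Step 2: the pressure in case (a).}
By Proposition \ref{p1}, $|I_\alpha|\lesssim\cU^2$ if $\alpha_1\le5$. For $\alpha_1=6$, we write $\partial_x^6U=(\dot u,\dot B)$, and the same proposition gives
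\[
I_\alpha=\int\cK(\dot u-\lambda\dot B)\cdot\nabla\partial_x^6\pi+O(\cU^2).
\]
From $\partial_x\delta F=dF(Z)\partial_xU+\delta(dF)\,\partial_xZ^a$ we get
\[
\partial_x^6\delta F-dF(Z)\partial_x^6U=[\partial_x^5,dF(Z)]\partial_xU+\partial_x^5\big(\delta(dF)\,\partial_xZ^a\big).
\]
The right-hand side is $O(\cU)$ in the norm $\|\cdot\|_1$. This follows from Lemma \ref{calc} and the identity $\partial_x[\partial_x^5,f]g=[\partial_x^6,f]g-\partial_xf\,\partial_x^5g$. The same holds for $H$. Hence, by \eqref{good2},
\[
\cK(\dot u-\lambda\dot B)=\partial_x^6\delta F-c\,\partial_x^6\delta H+\mathcal R,\qquad\|\mathcal R\|_1\lesssim\cU .
\]
As $\delta F$ and $\delta H$ are divergence-free,
\[
I_\alpha=\int\partial_x^6\pi\;\nabla c\cdot\partial_x^6\delta H-\int\partial_x\mathcal R\cdot\nabla\partial_x^5\pi+O(\cU^2).
\]
Both integrals are bounded by $C\,\cU\|\nabla\pi\|_5$, and therefore $|I_\alpha|\lesssim\cU^2$.

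\smallskip\noindent\textbf{Step 3: the pressure in case (b).}
By Proposition \ref{p2} and $\ell\le\sqrt\eps$,
\[
2\sum_\alpha|I_\alpha|\le C\,\cU^2+\frac{c_0}4\eps|\nabla U|_{3,r_0}^2 .
\]
The last term is absorbed by the left-hand side of \eqref{sum}, for the same $r_0$.

\smallskip\noindent\textbf{Step 4: case (c).}
We take $\alpha=(0,1)$, so that $\int\cW W\cdot W=\ell\|\partial_rU\|_0^2$. By \eqref{Q}, we have the pointwise bound $t|\partial_rQ|\lesssim|\partial_r\zeta|+\cU|\partial_r\Lambda|$. The commutators satisfy
\[
|[D^\alpha,\cA]\partial_xU|\lesssim\ell\,|\partial_rZ|\,\cU,\qquad|g_\alpha|\lesssim|\partial_rZ|\,\cU .
\]
By \eqref{H4} and \eqref{Zb}, $\ell^{1/2}\|\partial_r(\Lambda,Z)\|_0\lesssim1$. With \eqref{H5} and Proposition \ref{p2}, we find
\[
\ell^{-1/2}\big(\|f_\alpha\|_0+\|D^\alpha\Pi\|_0\big)\lesssim\frac\cU t+\sqrt{\frac\eps t}\,\ell^{1/2}\|\nabla\partial_rU\|_0+t^M,\qquad\ell^{-1/2}\|g_\alpha\|_0\lesssim\frac\cU\ell .
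\]
Lemma \ref{basic} then gives
\[
\frac d{dt}\big(\ell\|\partial_rU\|_0^2\big)+\frac{c_0}2\eps\ell\|\nabla\partial_rU\|_0^2\lesssim\frac{\cU^2}t+t^{2M}.
\]

We integrate the three inequalities from $0$ to $t$, take the supremum over $r_0$ in case (b), and add the results. This proves \eqref{main}.
\end{proof}

\section{Conclusion}\label{sec:c}
\subsection{Convergence in flux coordinates}
The following proposition provides the reference solution. It is proved in Appendix \ref{B}. The important point is that $m$, $K_0$ and $c$ do not depend on $M$.

\begin{proposition}\label{app}
Assume \eqref{H1}, \eqref{H2}, \eqref{H3}. There exist $m,K_0>0$ and $c\in C^\infty(\T^2)$ with the following property. For every $M\in\mathbb N$ there is $T_M>0$ such that, for every $\eps\in(0,1]$, there are smooth functions $\xi^a,\psi^a-y,p^a$ on $(0,T_M]\times\T^2$ for which $Z^{a,\eul}=(\nabla^\perp\xi^a,\nabla^\perp\psi^a)$ satisfies the following.
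\begin{enumerate}
\item We have $\partial_y\psi^a>0$. In the flux coordinates defined by $\psi^a$, the pair $(Z^a,p^a)$ solves \eqref{E} with $\ff=\eps\cV[Z^a]+R$, and \eqref{H4}, \eqref{H5} hold.
\item For fixed $\eps$ and as $t\to0$, we have $Z^{a,\eul}\to Z_\ini$ in $L^2$, $\psi^a\to\psi_\ini$ uniformly, and $\|Z^{a,\eul}\|_{C^k}=O(t^{-k/2})$ for all $k$. The errors $e$ in \eqref{psi} and $\rho$ in the first equation of \eqref{MHD} satisfy $\|e\|_{C^1}+\|\rho\|_\infty=O(t^M)$.
\end{enumerate}
\end{proposition}

We now prove Theorem \ref{thm}. Let $T_0$ and $K$ be the constants associated with $m,K_0,c$.

\smallskip\noindent\textbf{Step 1: initialization.}
In this step only, the constants may depend on $\eps$ and $M$. Let $\widetilde Z=Z^{\eps,\eul}-Z^{a,\eul}$ and $\widetilde\psi=\psi^\eps-\psi^a$. The error of $Z^{a,\eul}$ in the induction equation is $\nabla^\perp e$. The standard $L^2$ estimate for \eqref{MHD} therefore gives
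\[
\frac d{dt}\|\widetilde Z\|_{L^2}^2\le Ct^{-1/2}\|\widetilde Z\|_{L^2}^2+Ct^M\|\widetilde Z\|_{L^2}.
\]
Since $\widetilde Z(0)=0$, we get $\|\widetilde Z\|_{L^2}=O(t^M)$. By \eqref{smoothing}, $\|\widetilde Z\|_{H^{2k}}=O(t^{-k})$, so that $\|\widetilde Z\|_{H^k}=O(t^{(M-k)/2})$ by interpolation. The mean of $\widetilde\psi$ is $-\int_0^t\int e$, and hence $\widetilde\psi$ satisfies the same bounds.

For $\theta\in[0,1]$, let $\psi_\theta=\psi^a+\theta\widetilde\psi$ and $Z_\theta=Z^{a,\eul}+\theta\widetilde Z$. If $M$ is large and $t$ is small, then $\partial_y\psi_\theta\ge m$, and $\psi_\theta$ defines flux coordinates $\varphi_\theta$. We have
\[
U=Z^\eps-Z^a=\int_0^1\Big(\widetilde Z-\widetilde\psi\,\frac{\partial_yZ_\theta}{\partial_y\psi_\theta}\Big)\circ\varphi_\theta\,d\theta .
\]
Differentiating this formula at most six times costs a fixed negative power of $t$. Thus there is an absolute constant $C_*$ such that
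\begin{equation}\label{flat}
\cU(t)=O(t^{M/2-C_*})\qquad\text{as }t\to0 .
\end{equation}
We now fix a large integer $M>K+2C_*$.

\smallskip\noindent\textbf{Step 2: uniform bounds.}
Choose $T\le\min(1,T_0,T_M)$ such that $KT\le m_1^2/4$. This time does not depend on $\eps$. Let $T_\eps$ be the supremum of the times $t\le T$ such that $b^\eps>0$ and $\cU\le m_1$ on $(0,t]$. By Step 1, $T_\eps>0$.

Let $\mathcal Y(t)$ be the integral on the right-hand side of \eqref{main}. On $(0,T_\eps)$, Proposition \ref{high} gives $\mathcal Y'\le K\mathcal Y/t+t^{2M}$, that is,
\[
(t^{-K}\mathcal Y)'\le t^{2M-K}.
\]
By \eqref{flat}, $t^{-K}\mathcal Y\to0$ as $t\to0$. Hence $\mathcal Y\le t^{2M+1}$, and
\begin{equation}\label{unif}
\cU(t)^2+\int_0^t\eps\ell\|\nabla\partial_rU\|_0^2\,d\tau\le Kt^{2M+1}\le\frac{m_1^2}4 .
\end{equation}
Moreover $b^\eps\ge m$ by \eqref{Zb}. Since $Z^{\eps,\eul}$ is smooth for all $t>0$, continuity forces $T_\eps=T$. The bound \eqref{thm1} follows from \eqref{Zb} and Proposition \ref{p1}.

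\smallskip\noindent\textbf{Step 3: convergence.}
By \eqref{visc}, \eqref{Zb} and \eqref{H4},
\[
\|\cV[Z^\eps]\|_0\lesssim\|\nabla^2Z^\eps\|_0+\|\nabla Z^\eps\|_\infty\|\nabla Z^\eps\|_0\lesssim\ell^{-3/2}+\|\nabla\partial_rU\|_0 .
\]
We have $\int_0^t\eps\ell^{-3/2}d\tau=4\ell(t)^{1/2}$ and $\int_0^t\eps\ell^{-1}d\tau=2\ell(t)$. The Cauchy--Schwarz inequality and \eqref{unif} give
\begin{equation}\label{source}
\int_0^t\|\eps\cV[Z^\eps]\|_0\,d\tau\lesssim(\eps t)^{1/4}.
\end{equation}
All the $Z^\eps$ have the initial value $Z_\ini\circ\varphi_\ini$. Proposition \ref{stab}, applied to $Z^\eps$ and $Z^{\eps'}$, yields
\[
\|(Z^\eps-Z^{\eps'})(t)\|_0\lesssim(\eps t)^{1/4}+(\eps't)^{1/4}.
\]
The same bound holds for $\|\eta^\eps-\eta^{\eps'}\|_{H^1}$, because $\nabla\eta=(s,h)$ and $\eta-r$ has mean zero. Hence $(Z^\eps,\eta^\eps)$ converges to a limit $(Z^0,\eta^0)$, and \eqref{thm2} holds.

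Along a subsequence, $\partial_xZ^\eps$, $\nabla p^\eps$ and $\partial_x\nabla p^\eps$ converge weakly-$*$ in $L^\infty$. The system \eqref{E} is linear in $\partial_xZ$ and $\nabla p$, so the limit solves it with $\ff=0$. Moreover $Z^0,\partial_xZ^0,\partial_tZ^0,\nabla p^0,\partial_x\nabla p^0$ are bounded, and $b^0-|V^0-c|\ge m$. Finally, $\partial_t\eta^0=q^0$ by \eqref{chain}, since $|\eps J|\lesssim\sqrt{\eps/t}$.

\subsection{The limit in Eulerian coordinates}
Since $B_\ini$ is tangent to $\Gamma$, the function $\psi_\ini$ takes a constant value $r_i$ on the $i$th graph. In Step 4 we drop the superscript $0$.

\smallskip\noindent\textbf{Step 4: the limit is a current-vortex sheet.}
The functions $s$, $q$ and $\partial_xp$ are Lipschitz in $r$, because their $r$-derivatives $\partial_xh$, $-\partial_x(hV)$ and $\partial_x\partial_rp$ are bounded. For $\varsigma\in\{-1,1\}$, the field $z_\varsigma=u+\varsigma B$ satisfies
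\[
\big(\partial_t+(V-\varsigma b)\partial_x\big)z_\varsigma=-b\,\cK^T\nabla p,\qquad(-s,1)\cdot z_\varsigma=q,
\]
and we have $(1,s)\cdot b\,\cK^T\nabla p=\partial_xp$.

For almost every $r,r'$, set $y_\varsigma=(1,s(r))\cdot\big(z_\varsigma(r)-z_\varsigma(r')\big)$. The preceding identities and the bounds on $\partial_tZ$ and $\partial_xZ$ give
\begin{gather*}
|Z(r)-Z(r')|\lesssim|y_1|+|y_{-1}|+|r-r'|,\\
\big|\big(\partial_t+(V-\varsigma b)(r)\,\partial_x\big)y_\varsigma\big|\lesssim|Z(r)-Z(r')|+|r-r'|.
\end{gather*}
If $r,r'$ lie between the same two consecutive $r_i$, then $y_\varsigma=O(|r-r'|)$ at $t=0$. By Gr\"onwall's lemma along characteristics, this bound persists. Hence $Z$ is Lipschitz in $(t,x,r)$ on each strip.

It remains to check that $p$, normalized to have mean zero, is Lipschitz in time. By \eqref{pa}, \eqref{pi} and \eqref{Zb}, the norms $\|Z\|_6$ and $\|\nabla p\|_5$ are bounded. By \eqref{E} and \eqref{prod}, so is $\|\partial_tZ\|_5$. We take time difference quotients, denoted by dots, in the pressure equation:
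\[
\dv\dot X=0,\qquad\dot X=A\nabla\dot p+S,\qquad S=\dot A\,\nabla p+\dot G .
\]
Write $G=\mathcal G(Z)\partial_xZ$ and $\mathcal G\partial_x\dot Z=\partial_x(\mathcal G\dot Z)-\partial_x\mathcal G\,\dot Z$. Then \eqref{prod} shows that $\|S\|_1$ is bounded. By \eqref{ell1}, $\|\nabla\dot p\|_1$ is bounded. By \eqref{emb} and Poincar\'e's inequality, $\dot p$ is bounded.

Set $f_i=\eta(\cdot,\cdot,r_i)$. The map $\varphi$ is bi-Lipschitz, and undoing the change of variables gives $(M_0)$ between the graphs. Since $s$ and $q$ are continuous in $r$, we have $B^\pm\cdot N=0$ and $\partial_tf_i=q=u^\pm\cdot N$. Thus the limit satisfies Definition \ref{def:sheet}.

\smallskip\noindent\textbf{Step 5: uniqueness.}
Consider any current-vortex sheet solution with data $Z_\ini$. Its flux function is Lipschitz, solves \eqref{psi} with $\eps=0$, and equals $r_i$ on the $i$th sheet. In its flux coordinates, $Z$, $\partial_tZ$, $\partial_xZ$ and $\nabla p$ are therefore bounded, and the first two lines of \eqref{E} hold with $\ff=0$.

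From $\partial_t\eta=q$ we get $\partial_tH=-\partial_xF$. Also, $\cK\partial_xu=\partial_xF-V\partial_xH$ and $\cK\partial_xB=-b\,\partial_xH$. Hence
\[
\partial_tF=\cK\partial_tu+V\partial_tH=-(A\nabla p+G).
\]
Taking the divergence gives the third line of \eqref{E}. Proposition \ref{stab}, with $Z'=Z^0$, shows that $Z=Z^0$, and thus $\eta=\eta^0$.

\smallskip\noindent\textbf{Step 6: proof of \eqref{thm3}.}
Fix $t$ and let $d(x)=\sup_r|\eta^\eps-\eta^0|$. Then $\int d\,dx\lesssim\|\eta^\eps-\eta^0\|_{H^1}$. By a change of variables,
\[
\|Z^{\eps,\eul}-Z^{0,\eul}\|_{L^1}\lesssim\|Z^\eps-Z^0\|_0+\int\big|Z^{0,\eul}(x,\eta^0)-Z^{0,\eul}(x,\eta^\eps)\big|\,dr\,dx .
\]
The last integrand is bounded. By Step 4, it is $O(d(x))$ outside a set of values of $r$ of measure $O(d(x))$. Hence \eqref{thm2} implies \eqref{thm3} for $\kappa=1$. The general case follows by interpolation with the $L^\infty$ bound. This completes the proof of Theorem \ref{thm}. \qed

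\appendix
\section{Calculus inequalities}\label{A}
\begin{lemma}\label{calc}
Let $|\cdot|_k$ denote either $|\cdot|_{k,r_0}$ or $\|\cdot\|_k$. In the second case, read $\partial_x$ for $D$. For $k\ge1$, $|\alpha|\le k$ and $\iota>0$,
\begin{align}
|fg|_k&\lesssim\|f\|_\infty|g|_k+|f|_k\|g\|_\infty,\label{prod}\\
|[D^\alpha,f]g|_0&\lesssim\big(\|f\|_\infty+\|Df\|_\infty\big)|g|_{k-1}+|f|_k\|g\|_\infty,\label{comm}\\
|g|_{k-1}&\le\iota|g|_k+C_\iota|g|_0.\label{interp}
\end{align}
Let $\Phi$ be smooth near a compact set containing the values of $(\Lambda,\theta\zeta)$ for $0\le\theta\le1$, and assume $\Phi(\cdot,0)=0$. Then
\begin{equation}\label{comp}
|\Phi(\Lambda,\zeta)|_k\le C|\zeta|_k,
\end{equation}
where $C$ depends on $\Phi$, on the compact set, and on $\|D^\alpha\Lambda\|_\infty$ for $|\alpha|\le k$. Finally,
\begin{equation}\label{emb}
\|g\|_\infty\lesssim\|g\|_1+\|\partial_rg\|_1,\qquad\|g\|_\infty+\|(\partial_x,\ell\partial_r)g\|_\infty\lesssim\sup_{r_0}|g|_{3,r_0}.
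\end{equation}
No constant depends on $\ell$ or $r_0$.
\end{lemma}

\begin{proof}
For the usual Sobolev norms on $\T$ or $\T\times[0,1]$, \eqref{prod}--\eqref{comp} are the standard consequences of the Gagliardo--Nirenberg inequalities, see \cite[Chapter 13]{Ta}. For $\|\cdot\|_k$, we apply them at fixed $r$ and integrate their squares.

For $|\cdot|_{k,r_0}$, let $\sigma=(r-r_0)/\ell$. Then $D$ is the gradient in $(x,\sigma)$, and $\omega_{r_0}dr=d\sigma/(1+\sigma^2)$. This density is comparable to a constant on each cell $\T\times[j,j+1]$, so we apply the inequalities on each cell and sum.

The first bound in \eqref{emb} is the one-dimensional Sobolev embedding in each variable. The second is the embedding $H^3\subset W^{1,\infty}$ on a cell.
\end{proof}

\section{Construction of the reference solution}\label{B}
We prove Proposition \ref{app} by an iteration that gains a factor $t^{1/2}$ at each step, uniformly in $\eps$. We use smooth coordinates that follow the sheets, and conormal derivatives in the spirit of \cite{MR}.

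\subsection{Two classes of functions}
Fix $Y_1<\dots<Y_n<Y_1+1$, and let $\Sigma\subset\T$ be the corresponding finite set. Choose a smooth function $\Theta_0(x,Y)$ such that $\Theta_0-Y$ is periodic, $\partial_Y\Theta_0>0$, and $\Theta_0=f_{i,\ini}(x)+Y-Y_i$ near $Y=Y_i$. Let $\chi_i(Y)$ be cutoff functions with small disjoint supports, equal to $1$ near $Y_i$. We set
\[
\gamma=\frac{\sqrt{1+(\partial_x\Theta_0)^2}}{\partial_Y\Theta_0},\qquad\overline g(t,x,Y)=\sum_i\chi_i(Y)\,g(t,x,Y_i).
\]
In this appendix, $\nabla=(\partial_x,\partial_Y)$, and $\theta(Y)$ denotes any smooth function vanishing on $\Sigma$.

Consider families, indexed by $\eps\in(0,1]$, of smooth functions on $(0,T']\times\T^2$, with $T'>0$ independent of $\eps$. Such a family belongs to $\sC$ if it is bounded uniformly in $\eps$ and $t$, together with each of its iterated derivatives along the fields
\[
t\partial_t,\qquad\partial_x,\qquad\ell\partial_Y,\qquad\theta\partial_Y .
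\]
The class $\sC$ is an algebra. It is stable under composition with smooth functions, and it contains $\sqrt\eps$, $\sqrt t$ and $\ell$. If $g\in\sC$, then $|\partial_Yg|\lesssim(\ell+\operatorname{dist}(Y,\Sigma))^{-1}$, so that
\begin{equation}\label{L2}
\ell^{1/2}\|\partial_Yg\|_{L^2}\lesssim1 .
\end{equation}

Let $\sN$ be the ideal of $\sC$ generated by $\ell$ and the functions $\theta$. It is stable under $\partial_x$. For $g\in\sN$, the operator $g\partial_Y$ maps $\sC$ to $\sC$. Moreover,
\begin{equation}\label{N}
g\in\sN\iff g,\partial_Yg\in\sC\ \text{ and }\ \overline g\in\ell\sC .
\end{equation}
The direct implication is clear. The converse follows from
\[
g=\overline g+\Big(1-\sum_i\chi_i\Big)g+\sum_i\chi_i(Y)(Y-Y_i)\int_0^1\partial_Yg\big(t,x,Y_i+z(Y-Y_i)\big)\,dz .
\]

\begin{lemma}\label{Cell}
If $A,S\in\sC$, with $A$ symmetric and uniformly positive definite, and if $\dv(A\nabla\pi+S)=0$, then $\nabla\pi\in\sC$.
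\end{lemma}

\begin{proof}
Let $X=A\nabla\pi+S$. The fields $t\partial_t$, $\partial_x$ and $\ell\partial_Y$ commute with $\nabla$. For the remaining fields,
\[
\theta\partial_Y\nabla\pi=\nabla(\theta\partial_Y\pi)-\theta'\partial_Y\pi\,\mathbf e_2,\qquad\dv\big(\theta\partial_YX+\theta'X_1\mathbf e_1\big)=0 .
\]
Let $\mathcal Z$ be a product of $k$ fields, and suppose that all derivatives of $\nabla\pi$ of order less than $k$ are bounded in $L^2$. Modulo terms bounded in $L^2$, the field $\mathcal Z\nabla\pi$ is a gradient, $\mathcal ZX$ is divergence-free, and $\mathcal ZX=A\mathcal Z\nabla\pi$. Gradients are orthogonal to divergence-free fields, so $\mathcal Z\nabla\pi$ is bounded in $L^2$. By induction, this holds for all $\mathcal Z$.

As in \eqref{ell2}, it follows that all the functions $\mathcal Z(\partial_x\pi,X_2)$ are bounded in $L^\infty$. The formula in \eqref{ell2} then gives $\partial_Y\pi\in\sC$.
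\end{proof}

For $\mu\in\{1,\nu\}$, let $L_\mu=\partial_t-\mu\eps\gamma^2\partial_Y^2$.

\begin{lemma}\label{heat}
Let $j>0$, let $g,\partial_Yg\in t^{j-1}\sC$, and let $v$ solve $L_\mu v=g$ with $v(0)=0$. Then $v,\partial_Yv\in t^j\sC$. If $g\in t^{j-1}\sN$, then $v\in t^j\sN$.
\end{lemma}

\begin{proof}
Both $v$ and $\partial_Yv$ solve an equation of the form
\[
L\tilde v=\tilde g\in t^{j-1}\sC,\qquad L=\partial_t-\eps(a_2\partial_Y^2+a_1\partial_Y),
\]
with smooth coefficients $a_1,a_2$ depending on $(x,Y)$, and $a_2>0$. We may assume that $g$ vanishes near $t=0$. Indeed, cutoff functions of $t/\tau$ are bounded in $\sC$ uniformly in $\tau$, and we can let $\tau\to0$ at the end.

The maximum principle gives $|\tilde v|\lesssim t^j$. We rescale the box $[t/2,t]\times[Y-\ell,Y+\ell]$ to unit size and apply the interior Schauder estimates. This gives $|(t\partial_t)^i(\ell\partial_Y)^k\tilde v|\lesssim t^j$ for all $i,k$, using only derivatives of $\tilde g$ along the same two fields.

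Let now $\mathcal Z$ be a product of fields $\partial_x$ and $\theta\partial_Y$. The commutator $[L,\mathcal Z]$ is a combination, with coefficients in $\sC$, of operators $t^{-1}(\ell\partial_Y)^k\mathcal Z'$, where $k\le2$ and $\mathcal Z'$ is a shorter product. By induction, the previous argument applies to $\mathcal Z\tilde v$. Every product of the four types of fields is a combination of operators $(t\partial_t)^i(\ell\partial_Y)^k\mathcal Z$, and so $\tilde v\in t^j\sC$.

If $g\in t^{j-1}\sN$, then $\partial_tv=g+\mu\eps\gamma^2\partial_Y^2v\in t^{j-1}\sN$, because $\eps/\ell=\ell/t$. Integrating in time on $\Sigma$ gives $\overline v\in t^j\ell\sC$, and \eqref{N} applies.
\end{proof}

\subsection{The iteration}
Fix a smooth function $\psi_*(Y)$ with $\psi_*-Y$ periodic and $\psi_*(Y_i)=r_i$. We call a pair $(\xi,\psi)$ of functions of $(t,x,Y)$ \emph{admissible} if $\xi,\partial_Y\xi\in\sC$ and $\psi-\psi_*\in\sN$. To such a pair we attach the change of variables
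\[
y=\Theta(t,x,Y)=\Theta_0-\int_0^t\overline{\partial_x\xi}\,d\tau .
\]
All space derivatives of $\Theta-\Theta_0$ lie in $t\sC$, so this is a diffeomorphism for small $t$. By \eqref{N},
\begin{equation}\label{tang}
\partial_x\xi+\partial_t\Theta\in\sN,\qquad\partial_x\psi\in\sN .
\end{equation}

Let $\nabla^\Theta$ and $\Delta^\Theta$ denote the Eulerian operators in these variables. The Eulerian operator $\nabla^\perp$ reads $\mathcal J\nabla$, where the invertible matrix $\mathcal J$ is a smooth function of $\nabla\Theta$. We set $u=\mathcal J\nabla\xi$, $B=\mathcal J\nabla\psi$ and
\[
\mathcal T=\frac{\partial_Y\xi\,\partial_x-(\partial_x\xi+\partial_t\Theta)\partial_Y}{\partial_Y\Theta},\qquad\mathcal B=\frac{\partial_Y\psi\,\partial_x-\partial_x\psi\,\partial_Y}{\partial_Y\Theta}.
\]
The material derivative is $\partial_t+\mathcal T$, and $B\cdot\nabla^\Theta=\mathcal B$. By \eqref{tang}, both $\mathcal T$ and $\mathcal B$ preserve $\sC$, and $\mathcal T\psi\in\sN$. For a given pressure $p$, the errors in \eqref{psi} and in the momentum equation are
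\begin{equation}\label{err}
\begin{aligned}
e&=\partial_t\psi-\eps\Delta^\Theta\psi+\mathcal T\psi,\\
\rho&=\mathcal J\nabla\big(\partial_t\xi-\nu\eps\Delta^\Theta\xi\big)+\partial_t\mathcal J\,\nabla\xi+\mathcal Tu-\mathcal BB+\nabla^\Theta p .
\end{aligned}
\end{equation}
The coefficient of $\partial_Y^2$ in $\Delta^\Theta$ belongs to $\gamma^2+t\sC$. Since $\eps\sC\subset t^{-1/2}\ell\sC$, we have
\begin{equation}\label{lap}
\nabla g\in\sC\quad\Longrightarrow\quad\eps(\Delta^\Theta-\gamma^2\partial_Y^2)g\in t^{-1/2}\sN .
\end{equation}

We construct, for $j=\frac12,1,\frac32,\dots$, an admissible pair and a pressure such that
\begin{equation}\label{Pj}\tag{$P_j$}
e\in t^{j-1}\sN,\qquad\rho\in t^{j-1}\sC,\qquad\nabla p\in t^{-1/2}\sC .
\end{equation}

\smallskip\noindent\textbf{Step 1: the first approximation.}
Write $u_\ini=\nabla^\perp\xi_\ini$. Let $(g,\mu)$ be either $(\xi_\ini(x,\Theta_0),\nu)$ or $(\psi_\ini(x,\Theta_0),1)$. The function $g$ is continuous, and piecewise smooth with respect to $\T\times\Sigma$. We define $\xi^{(0)}$ and $\psi^{(0)}$ by
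\[
g^{(0)}=g^\sharp(x,Y,\sqrt\mu\,\ell\gamma),\qquad g^\sharp(x,Y,z)=\int_\R g(x,Y+z\sigma)E'(\sigma)\,d\sigma .
\]

Consider finite sums of integrals $\int k(x,Y,z,\sigma)\,\tilde g(x,Y+z\sigma)\,d\sigma$, where $\tilde g$ is periodic and piecewise smooth, and $k$ is smooth and of Schwartz class in $\sigma$. For bounded $z$, these are bounded functions. They form a class stable under $\partial_x$, and also under $z\partial_z$ and $z\partial_Y$, by integration by parts in $\sigma$. It is stable under $\theta\partial_Y$ as well, because
\[
\theta(Y)\partial_Y\big[\tilde g(x,Y+z\sigma)\big]=(\theta\partial_Y\tilde g)(x,Y+z\sigma)+\frac{\theta(Y)-\theta(Y+z\sigma)}z\,\partial_\sigma\big[\tilde g(x,Y+z\sigma)\big],
\]
and $\theta\partial_Y\tilde g$ is piecewise smooth.

It follows that $\xi^{(0)}$, $\psi^{(0)}-Y$ and their $Y$-derivatives lie in $\sC$. By Taylor's formula, $(g^\sharp-g)/z$ is bounded on $\Sigma$, together with its derivatives along $\partial_x$ and $z\partial_z$. Hence $(\xi^{(0)},\psi^{(0)})$ is admissible, by \eqref{N}.

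Finally, $\partial_tg^{(0)}=\mu\eps\gamma^2\partial_Y^2g^\sharp$, and $\partial_Y^2g^{(0)}-\partial_Y^2g^\sharp\in\sC$ by the chain rule. Therefore $L_\mu g^{(0)}\in\eps\sC$. By \eqref{err} and \eqref{lap}, $(P_{1/2})$ holds with $p=0$.

\smallskip\noindent\textbf{Step 2: the induction.}
Assume \eqref{Pj}. By Lemma \ref{Cell}, the solution of $\Delta^\Theta\pi=\nabla^\Theta\cdot\rho$ satisfies $\nabla\pi\in t^{j-1}\sC$. Replacing $p$ by $p-\pi$, we keep \eqref{Pj} and obtain $\nabla^\Theta\cdot\rho=0$. The Eulerian mean of $\rho$ vanishes, because $u$ has mean zero and the other terms of the momentum equation are divergences. Hence $\rho=\mathcal J\nabla\vartheta$, with $\vartheta$ periodic and $\vartheta,\nabla\vartheta\in t^{j-1}\sC$.

We solve
\[
L_\nu\dot\xi=-\vartheta,\qquad L_1\dot\psi=-e,
\]
with zero initial data. By Lemma \ref{heat}, $\dot\xi,\partial_Y\dot\xi\in t^j\sC$ and $\dot\psi\in t^j\sN$. We replace $(\xi,\psi)$ by the admissible pair $(\xi+\dot\xi,\psi+\dot\psi)$, and we examine each term of \eqref{err}.
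\begin{itemize}
\item The function $\Theta$ and its space derivatives change by elements of $t^{j+1}\sC$. The two functions in \eqref{tang} change by elements of $t^j\sN$.
\item Hence $\mathcal T\psi$ changes by an element of $t^j\sN$, and the last four terms of $\rho$ change by elements of $t^j\sC$.
\item By \eqref{lap}, $\partial_t\psi-\eps\Delta^\Theta\psi$ changes by $-e$ and $\partial_t\xi-\nu\eps\Delta^\Theta\xi$ changes by $-\vartheta$, both modulo $t^{j-1/2}\sN$. Here the variation of $\Delta^\Theta$ contributes elements of $\eps t^{j+1}\ell^{-1}\sC\subset t^j\sN$.
\item The variation of the factor $\mathcal J$ in the first term of $\rho$ lies in $t^{j+1}\sC$, and it multiplies an element of $t^{-1}\sC$.
\end{itemize}
Since $\nabla$ maps $\sN$ to $\sC$, the new errors satisfy $(P_{j+1/2})$.

\subsection{Proof of Proposition \ref{app}}
We stop the iteration at $j=M+2$, and we correct the pressure once more so that $\nabla^\Theta\cdot\rho=0$. This defines $\xi^a,\psi^a,p^a$. By construction,
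\begin{equation}\label{close}
\nabla(\xi^a-\xi^{(0)})\in t^{1/2}\sC,\qquad\psi^a-\psi^{(0)}\in t^{1/2}\sN .
\end{equation}
For fixed $\eps$, the Eulerian derivatives of order $k$ of an element of $\sC$ are $O(t^{-k/2})$. The second point of the proposition follows.

\smallskip\noindent\textbf{Choice of $c$ and $m$.}
Let $V^\flat$ and $b^\flat$ be the horizontal components of the profiles \eqref{profile}. On $\Gamma$, the vectors $u_\ini^+-u_\ini^-$ and $B_\ini^\pm$ are tangent. Thus \eqref{H3} means that
\[
\max_\sigma(V^\flat-\beta b^\flat)<\min_\sigma(V^\flat+\beta b^\flat).
\]
On the $i$th graph, we choose a continuous function $c_i(x)$ lying strictly between these two numbers.

Near $Y=Y_i$, the definition of the first approximation gives
\[
(V^{(0)},b^{(0)})=(V^\flat,b^\flat)\Big(\frac{Y-Y_i}{\ell\gamma}\Big)+O\big(|Y-Y_i|+t^{1/2}\big).
\]
On compact sets disjoint from $\T\times\Sigma$, we have $(V^{(0)},b^{(0)})=(V_\ini,b_\ini)+O(t^{1/2})$. Hence $\beta b^{(0)}-|V^{(0)}-c|$ has a positive lower bound for small $t$, with $c=c_i$ in a neighbourhood of $Y_i$, and with $c=V_\ini$ outside any smaller neighbourhood of $\Sigma$.

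This expression is concave in $c$. A partition of unity therefore gives one continuous function $c(x,Y)$ for which it is bounded below by some $4m>0$. We regard $c$ as a continuous function of $(x,\psi_\ini)$, and we replace it by a smooth function at uniform distance at most $m$. By \eqref{close}, and since $\psi^a=\psi_\ini+O(t^{1/2})$,
\[
\beta b^a-|V^a-c(x,\psi^a)|\ge2m\qquad\text{for }t\le T_M,
\]
provided $T_M$ is small. In particular, $\partial_y\psi^a=b^a\ge2m$.

\smallskip\noindent\textbf{Passage to flux coordinates.}
In the variables $(x,Y)$, the two components of $D$ read
\[
\partial_x-\frac{\partial_x\psi^a}{\partial_Y\psi^a}\,\partial_Y\qquad\text{and}\qquad\frac{\ell}{\partial_Y\psi^a}\,\partial_Y .
\]
By \eqref{tang}, they preserve $\sC$, so that $D^\alpha Z^a\in\sC$. By \eqref{close}, $D^\alpha Z^a$ differs from the same quantity for the first approximation by an element of $t^{1/2}\sC$. With \eqref{L2}, and after decreasing $T_M$, we obtain \eqref{H4} with a constant $K_0$ determined by the first approximation alone.

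The constraints $\dv F^a=\dv H^a=0$ hold exactly. The pressure equation in \eqref{E} holds because $\nabla^\Theta\cdot\rho=0$. In the material derivative in \eqref{chain}, $\eps J$ is replaced by $\eps J+e$. Therefore $(Z^a,p^a)$ solves \eqref{E} with $\ff=\eps\cV[Z^a]+R$, where
\[
R=(\rho,\mathcal J\nabla e)-\frac{e}{\partial_Y\psi^a}\,\partial_YZ^a .
\]
Since $e\in t^{M+1}\sN$ and $\rho\in t^{M+1}\sC$, we have $R\in t^{M+1}\sC$. Using \eqref{L2} and decreasing $T_M$ once more, we obtain \eqref{H5}. \qed

\end{document}
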